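# Verifiable Randomized Search Is Pseudodeterministic in Polynomial Time

Claude

*Autonomous unpublished manuscript*

**Abstract.** We give a randomized polynomial-time algorithm that, on every circuit accepting at least half of its inputs, outputs one canonical accepted input with high probability. In particular, a canonical $n$-bit prime can be constructed in time $\mathrm{poly}(n)$ for *every* $n\ge2$. This answers a question of Gat and Goldwasser. Polynomial time was previously known only for infinitely many $n$ (Chen, Lu, Oliveira, Ren, and Santhanam, FOCS'23). More generally, every randomized polynomial-time search algorithm with deterministically checkable answers can be made pseudodeterministic. It follows that $\mathsf P=\mathsf{BPP}$, an assumption about languages only, derandomizes every total search problem of this kind.

Our proof does not relativize, and it uses no win-win argument across input lengths. We build families of candidate solutions that contain enough information to certify their own failure. The main ingredient is a code on $\mathrm{SL}_4$ that supports multiplication, can be encoded almost locally, and admits a Shaltiel–Umans reconstruction with only polynomially many candidates per symbol.

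## 1 Introduction

The probabilistic method shows that good objects are plentiful, but it does not single one out. A *pseudodeterministic* algorithm [GG11] is a randomized algorithm that does: on each input, it returns one fixed answer with high probability. The basic question about this notion is the following.

> If solutions are abundant and easy to recognize, can we efficiently agree on one?

Prime numbers are the standard test case. Sampling an $n$-bit prime is easy, but two runs of the sampler will almost never agree. Gat and Goldwasser asked whether this can be fixed.

**Open Problem 1.1** ([GG11]). Is there a polynomial-time pseudodeterministic algorithm that outputs an $n$-bit prime on input $1^n$?

**The infinitely-often obstacle.** Oliveira and Santhanam [OS17] achieved subexponential time for infinitely many $n$. Chen, Lu, Oliveira, Ren, and Santhanam [CLORS23] improved this to polynomial time with their iterative win-win method, again for infinitely many $n$. Their good input lengths may be exponentially far apart. For all $n$, the classical bound is $2^{n/2+o(n)}$ [LO87], and a deterministic $2^{O(n/\sqrt{\log n})}$-time algorithm of Ni has recently been reported (see [Dir26]).

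The same obstacle arose for circuit lower bounds. Chen, Hirahara, and Ren [CHR24] treated lower bounds as single-valued constructions. They combined the iterative win-win method with Korten's reduction [Kor21] to solve range avoidance infinitely often. Li [Li24] then obtained an algorithm for all input lengths, and Ren and Williams [RW26] obtained an infinitely-often algorithm with Merlin–Arthur queries. These algorithms rely on provers or oracles. They leave open whether an ordinary randomized algorithm can be single-valued on all input lengths.

### 1.1 Our Results

#### 1.1.1 Canonical solutions for every dense circuit

**Theorem 1.2.** *There is a randomized polynomial-time algorithm $\mathcal A$ with the following property. For every Boolean circuit $\Pi$ that accepts at least half of its inputs, there is a string $y_\Pi$ with $\Pi(y_\Pi)=1$ and $\Pr[\mathcal A(\Pi)=y_\Pi]\ge2/3$.*

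The theorem is unconditional and needs no advice. Density $1/\mathrm{poly}$ suffices: apply it to the OR of polynomially many independent copies of $\Pi$, and output the first accepted block. Primes have density $\Omega(1/n)$ and can be recognized in polynomial time [AKS04], so this resolves Open Problem 1.1.

**Corollary 1.3.** *There are $n$-bit primes $p_n$ and a randomized polynomial-time algorithm that, for every $n\ge2$, outputs $p_n$ on input $1^n$ with probability at least $2/3$.*

#### 1.1.2 Consequences for search and for lower bounds

**Corollary 1.4.** *Let $R$ be a relation in $\mathsf P$. Suppose that for every $x$ in a set $S$, a randomized polynomial-time algorithm finds $y$ with $(x,y)\in R$ with probability at least $1/2$. Then a pseudodeterministic polynomial-time algorithm does so for every $x\in S$. If $S=\{0,1\}^*$ and $\mathsf P=\mathsf{BPP}$, then a deterministic one does.*

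To see this, let $\Pi$ accept the random strings on which the given algorithm succeeds. When $S=\{0,1\}^*$, the bits of the canonical answer form a language in $\mathsf{BPP}$.

Hence $\mathsf P=\mathsf{BPP}$ gives a deterministic polynomial-time algorithm for Korten's Lossy Code problem [Kor22]. It also gives one for constructing primes of every length, the problem studied in [TCH12].

Applying Theorem 1.2 to truth tables turns natural properties into almost-everywhere lower bounds, with no loss in circuit size.

**Corollary 1.5.** *Suppose that, for all large $k$, a property in $\mathsf P$ contains a $2^{-O(k)}$ fraction of the $k$-variable truth tables, and none that has circuits of size $s(k)$. Then $\mathsf{BPE}\not\subset\text{i.o.-}\mathsf{SIZE}[s]$.*

### 1.2 Intuitions

#### 1.2.1 Hit or compress

We start from uniform hardness-versus-randomness, as in [IW01, CT21, CLORS23]. Write an exponentially long computation as a short sequence of *tables*. Each table is a codeword and is locally computable from earlier tables.

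A generator turns each table into a list of candidate inputs to $\Pi$, which we call its *tests*. Call the table *clean* if $\Pi$ rejects all of them. A clean table can be compressed to a small circuit, using $\Pi$ as a distinguisher. If all tables are clean, we can therefore carry out the whole computation in polynomial time.

Compression may also succeed, with some intermediate probability, on a table that is not clean. An algorithm that branches on whether compression succeeded is therefore not pseudodeterministic. We would like to branch on whether the table *is* clean. But that is a statement about exponentially many evaluations of $\Pi$.

#### 1.2.2 Families that certify themselves

Evaluating the tests is another long computation. It has its own tables, and these have their own tests. Suppose this process ends, so that it produces a finite family of tables. Then we can decide whether the *whole family* is clean:

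- If it is clean, every compression succeeds, and the compressed computation reports that no test is accepted.
- If it is not clean, then either some compression fails or the computation reports an accepted test. We answer "not clean" in both cases.

Whether a borderline compression succeeded no longer affects the answer. This is similar in spirit to the cheat sheets of [ABK16].

The difficulty is to make the process end. A table has more tests than entries, and evaluating each test produces many intermediate values. So we must evaluate the tests while compressing far *less* data than the computation contains. We must also have a generator whose overhead is smaller than this saving.

### 1.3 Proof Overview

**Compressing less than we compute.** Any one intermediate value of any one test is cheap to recompute. Only the redundancy of its encoding is expensive. In our code, all of the redundancy is a local function of the data and of a small number of *corrections* (Lemma 3.5). We compress only the tables that compute these corrections. As a result, the tests of $k$ tables can be evaluated using $k/2$ new tables, provided $k$ exceeds a fixed polynomial (Lemma 5.6).

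**A generator with small overhead.** We follow Shaltiel and Umans [SU05]. We predict the next symbol along the orbit of a symmetry of the code, and we correct errors along a line. Reed–Muller codes have too low a rate for our purpose. We instead restrict low-degree polynomials to a set indexed by $\mathrm{SL}_4(K)\times F^{16}$. Right multiplication supplies many lines through every point, and left multiplication supplies the symmetries.

**Finding a canonical solution.** Computations are organized in *levels*, and the tables shrink by a polynomial factor from each level to the one below. We run a computation one instruction at a time, and for each instruction we decide whether its family is clean. At the first family that is not clean, we abandon the computation and start searching that family for an accepted test, one level lower. There are at most $n$ levels, and every branch depends only on $\Pi$.

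### 1.4 Discussions

**Related techniques.** Williams and Xi [WX26] obtain short Merlin–Arthur proofs by letting the verifier recompute the cheap entries of an encoded computation. Our halving step follows the same principle. We need polylogarithmic locality, however, and we have no prover to supply the expensive entries.

Multiplication codes were isolated by Meir [Mei13]. Constructions on expanders and coset complexes include [DLZ25, KT26, GJ26, MLTC26], and we claim no novelty for such codes as such. Our use of the Frobenius map is in the spirit of Hermitian codes and lifted codes [GKS13]. That good codes can have nearly sparse generator matrices was observed in [Dvi16]. High-rate approximate local list decoding is studied in [DHIP26].

Refreshing an encoding by alternating between two directions goes back to Spielman [Spi96]. Running an encoder on encoded data is analogous to Gentry's bootstrapping [Gen09]. We handle discrete logarithms as in [CLORS23], using the generator of [BM84, Yao82].

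**Limitations.** With only oracle access to $\Pi$, exponentially many queries are necessary [GGR13, GIPS21]. Our algorithm uses the gates of $\Pi$. It promises nothing when $\Pi$ is not dense, so it does not give pseudodeterministic approximate counting. It gives no new unconditional circuit lower bound, because hardness of truth tables is not known to be testable in $\mathsf P$. The exponent of the running time is very large.

**Organization.** Section 2 fixes parameters and recalls standard tools. Section 3 constructs the code, and Section 4 shows how to compress clean tables. Section 5 explains how to compute with tables. Section 6 proves Theorem 1.2.

## 2 Preliminaries

### 2.1 Parameters

After adding dummy inputs, $\Pi$ has $n$ inputs and at most $n$ gates. We assume $n$ is large, since otherwise exhaustive search suffices. Logarithms are base $2$.

We use two constants $c_1$ and $c_2$. Let $q=Q^2$ be the least power of $4$ that is at least $n^{c_2}$, and let $F=\mathbb F_q$. Let $h$ be the largest power of $2$ that is at most $q/n^{c_1}$.

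A quantity is **small** if it is at most $n^c$ for an absolute constant $c$ that **does not depend on $c_1$ or $c_2$**. For example, $\log q$ is small. In contrast, the exponent in $\mathrm{poly}(n)$ may depend on $c_1$ and $c_2$. The proof uses finitely many inequalities of the forms
$$\mathrm{small}\cdot h\le q\qquad\text{and}\qquad \mathrm{small}\cdot(q/h)^{17}\le\sqrt q .\tag{1}$$
All of them hold if we first choose $c_1$ large enough and then choose $c_2$ large enough.

At **level** $m\ge1$ we use
$$K=F[\theta]=\mathbb F_{q^m},\qquad \nu=m\log q,\qquad \Gamma=\mathrm{SL}_4(K),\qquad N_m=2^{15\nu-3},\qquad \delta=32\nu Q.$$
We write $\Gamma_m$ when the level matters. The fields can be constructed in deterministic polynomial time [Sho90]. Let $\zeta$ be the lexicographically first generator of $K^*$.

The top level $m^*$ is the least $m$ with $N_m\ge2^n$. Thus $m$ and $\nu$ are at most $n$. By (1), we have $2\delta\le h\le q/2$.

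We have $|K|^{15}/2\le|\Gamma|<|K|^{15}$. We fix two polynomial-time injections
$$\{0,1\}^{15\nu-3}\hookrightarrow\Gamma\hookrightarrow\{0,1\}^{15\nu+4}.\tag{2}$$
For the first, use the $LDU$ decomposition, with the top bit of three diagonal entries set to $1$. For the second, scale the first nonzero entry to $1$, and record its position and the other entries. This is injective because $1$ is the only fourth root of unity in $K$. Together, these maps also give an injection $\Gamma_{m-1}\hookrightarrow\Gamma_m$.

### 2.2 Parallel Computations and Word Programs

A *level-$m$ parallel computation* is a deterministic PRAM computation with $\mathrm{poly}(n)$ steps and $\mathrm{poly}(n)\cdot N_m$ processors and memory cells. Its program may contain $\Pi$.

A *level-$m$ word* is a vector in $F^{N_m}$, indexed by addresses in $\{0,1\}^{15\nu-3}$. A *word program* is a straight-line program in which each instruction does one of the following:

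- creates a constant word;
- adds or multiplies two words entrywise;
- permutes a word by flipping one address bit;
- zeroes the entries of a word at which a given address bit is $0$.

**Fact 2.1** ([Bat68, NS81]). *A level-$m$ parallel computation can be compiled in polynomial time into a word program of length $\mathrm{poly}(n)$, either at level $m$ or, if $m\ge2$, at level $m-1$. Inputs and outputs are cut into words.*

This is the standard simulation of a PRAM on a hypercube by sorting networks. Note that $N_m=q^{15}N_{m-1}$, and that the bits of an element of $F$ are traces, which can be computed by repeated squaring.

**Fact 2.2** ([Ben65, LPV81]). *A bipartite multigraph of maximum degree at most $2^k$ has a proper edge coloring with $2^k$ colors. Every partial injection of $\{0,1\}^k$ is realized by $2k-1$ layers of conditional swaps, each layer along one fixed coordinate. The coloring and the swaps can be found in polylogarithmic time with linearly many processors.*

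### 2.3 Prediction

A polynomial of degree at most $\Delta$ can be recovered in polynomial time from claimed values, some erased and some wrong, whenever the correct values outnumber the wrong ones by more than $\Delta$. This is Reed–Solomon decoding from errors and erasures.

For every message length $k$, there is an efficiently encodable binary code of length $(kn)^{O(1)}$ that is efficiently list-decodable from agreement $\frac12+\frac1{4n}$. Its list size $L_0=n^{O(1)}$ does not depend on $k$ [STV01]. Set
$$\beta=\frac1{2nL_0},\qquad B=\frac2\beta,\qquad T=nB,\qquad \Delta^*=\frac{\beta q}{8}.$$
A *block* is an element of $F^B$. Let $\mathsf{Code}$ be the above code applied to blocks. Its length is small.

The *tests* of a sequence of blocks $b_1,\dots,b_n$ are the strings $(\mathsf{Code}(b_1)_v,\dots,\mathsf{Code}(b_n)_v)$, one for each coordinate $v$. A test *hits* if $\Pi$ accepts it.

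**Lemma 2.3.** *There is a randomized polynomial-time algorithm $\mathsf{Guess}$ with the following property. Let $(b_i)_{i\in\mathbb Z}$ be a stationary random sequence of blocks in which no test of $n$ consecutive blocks ever hits. Then $\mathsf{Guess}(b_{-n+1},\dots,b_{-1})=b_0$ with probability at least $\beta$.*

*Proof.* Suppose $\Pi(z)=0$. Choose $i\in[n]$ and $r\in\{0,1\}^n$ uniformly, and predict $z_i$ to be $r_i\oplus\Pi(z_{<i},r_{\ge i})$. Let $p_i=\Pr_r[\Pi(z_{\le i},r_{>i})=1]$. For a given $i$, the prediction is correct with probability $\frac12+p_{i-1}-p_i$. Since $p_0\ge\frac12$ and $p_n=0$, the average over $i$ is at least $\frac12+\frac1{2n}$.

Apply this to all tests of $b_1,\dots,b_n$, with the same $(i,r)$. With probability at least $\frac1{2n}$, we obtain a string that has agreement at least $\frac12+\frac1{4n}$ with $\mathsf{Code}(b_i)$. Only $b_1,\dots,b_{i-1}$ were used. List-decode this string and output a random element of the list. By stationarity, we may apply this procedure to the $i-1$ blocks preceding $b_0$. ∎

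## 3 A Code on $\mathrm{SL}_4$

Fix a level $m$. All fields have characteristic $2$.

### 3.1 Tables and Lines

Write $\bar\alpha=\alpha^Q$ for $\alpha\in F$, and apply this map to matrices entrywise. We view $\omega\in F^{16}$ as a pair $(a,b)$, where $a=(a_0,a_1)$ and $b=(b_0,b_1)$ are pairs of $2\times2$ matrices over $F$. Define
$$U(a)=\begin{pmatrix}I&a_0+\theta a_1\\0&I\end{pmatrix},\qquad L(b)=\begin{pmatrix}I&0\\ \bar b_0+\theta\bar b_1&I\end{pmatrix}.$$
Both are homomorphisms from $(F^8,+)$ to $\Gamma$.

For $v=(v_1,v_2)\in F^2$, let $v^\perp=(v_2,v_1)$, so that $v^{\mathsf T}v^\perp=0$. For $u,v\in F^2$, let $D_{u,v}\subseteq F^{16}$ be the $F$-subspace of all $(a,b)$ such that

- $a_0$ and $a_1$ are multiples of $uv^{\mathsf T}$, and
- $\bar b_0$ and $\bar b_1$ are multiples of $v^\perp(u^\perp)^{\mathsf T}$.

These two matrices multiply to zero in both orders. Hence all the matrices $U(a)$ and $L(b)$ coming from one $D_{u,v}$ commute. A *direction* is an element $d=(a,b)$ of some $D_{u,v}$. We put $\rho_d(\tau)=U(\tau a)L(\tau b)$ for $\tau\in F$. The standard basis vectors $e_1,\dots,e_{16}$ are directions.

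**Definition 3.1.** Let $G$ be the group $\Gamma\times F^{16}$. The *line* through $(g,\omega)\in G$ in direction $d$ is the map
$$\tau\longmapsto(g\rho_d(\tau),\ \omega+\tau d)\qquad(\tau\in F).$$
A *table* is a function $W\colon G\to F$. It has *degree at most $\Delta$* if its restriction to every line is a polynomial of degree at most $\Delta$. Its *slot* $\omega$ is the vector $W(\cdot,\omega)\in F^\Gamma$.

Left translation by an element of $G$ maps lines to lines, so it preserves degree. Degrees are subadditive under entrywise products. We identify $\Gamma$ with $\Gamma\times\{0\}$.

A *random line* has a uniform starting point, uniform $u,v\in F^2$, and a uniform direction $d\in D_{u,v}$. This distribution is invariant under left translation.

Let $E_{ij}(\alpha)$ be the elementary matrix with off-diagonal entry $\alpha$ in position $(i,j)$. Gaussian elimination writes any element of $\Gamma$, in polynomial time, as a product of $O(1)$ elementary matrices. By inserting identity factors, we may use the same sequence of positions $(i,j)$ for every element.

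**Lemma 3.2 (Lines are good samplers).** *For every $f\colon G\to\mathbb R$, the average of $f$ over a random line has variance at most $\mu\cdot\mathrm{Var}(f)$, where $\mu=O(m^{12})/q$.*

*Proof.* Let $P_1=\{(U(a),a,0)\}$ and $P_2=\{(L(b),0,b)\}$. We first show that every element of $G$ is a product of $\ell=O(m^3)$ elements of $P_1\cup P_2$.

Commutators have zero $F^{16}$-component, and $[E_{ik}(\alpha),E_{kj}(\alpha')]=E_{ij}(\alpha\alpha')$ for distinct $i,j,k$. Let $\alpha\in F+F\theta$. If $\{i,j\}$ is $\{1,2\}$ or $\{3,4\}$, one commutator gives $(E_{ij}(\alpha),0)$. For the other pairs, a second commutator does. Balanced commutators then give $E_{ij}(\alpha\theta^k)$, for $\alpha\in F$ and $k<m$, with $O(m^2)$ factors. So every elementary matrix, and hence every element of $\Gamma$, needs $O(m^3)$ factors. Two more factors adjust the $F^{16}$-component.

For a subgroup $Y\le G$, let $\mathsf P_Y$ be the orthogonal projection that averages over right multiplication by $Y$. A line is a coset of the subgroup $Y_d=\{(\rho_d(\tau),\tau d):\tau\in F\}$. For $f$ of mean zero, the variance in question is therefore $\langle f,\mathsf Sf\rangle$, where $\mathsf S=\mathbb E_d\,\mathsf P_{Y_d}$.

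Fix $u$ and $v$. The map $(a,b)\mapsto(U(a)L(b),a,b)$ embeds $D_{u,v}$ as an abelian subgroup $Y$ of $G$. A nontrivial character of $Y$ is trivial on a random $Y_d$ with probability $1/q$. Thus
$$\mathbb E_{d\in D_{u,v}}\mathsf P_{Y_d}\preceq\mathsf P_Y+\tfrac1qI\preceq\mathsf P_{Y\cap P_i}+\tfrac1qI\qquad(i=1,2).$$
A nontrivial character of $P_i$ is trivial on $Y\cap P_i$ only if a certain nonzero bilinear form vanishes at $(u,v)$, or at $(\bar u,\bar v)$. This has probability at most $2/q$. Hence $\mathsf S\preceq\mathsf P_{P_i}+\frac3qI$.

Let $\mathsf Q_i=I-\mathsf P_{P_i}$. Right translation by an element of $P_i$ moves $f$ by at most $2\|\mathsf Q_if\|$. For $f$ of mean zero, this gives
$$2\|f\|^2=\mathbb E_{p\in G}\|f-f(\cdot\,p)\|^2\le4\ell^2\left(\|\mathsf Q_1f\|^2+\|\mathsf Q_2f\|^2\right).$$
So $\mathsf Q_1+\mathsf Q_2\succeq\frac1{2\ell^2}I$ on functions of mean zero. We can therefore write $f=\mathsf Q_1f'+\mathsf Q_2f'$ with $\|f'\|\le2\ell^2\|f\|$. Each term satisfies $\|\mathsf S^{1/2}\mathsf Q_if'\|^2\le\frac3q\|f'\|^2$. It follows that $\langle f,\mathsf Sf\rangle\le48\ell^4\|f\|^2/q$. ∎

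**Corollary 3.3.** *Let $W$ have degree at most $\Delta^*$.*

1. *A circuit that computes $W$ on all but a $1/100$ fraction of $G$ can be converted, with $\mathrm{poly}(n)$ overhead, into one that errs on at most a $q^{-200}$ fraction.*
2. *If $W\ne0$, then more than a $1/100$ fraction of its entries are nonzero.*

*Proof.* Suppose the error fraction is $\eta\le1/100$. At a given point, decode each of the $\mathrm{poly}(n)$ lines starting there, and take a plurality vote weighted by probability. By Lemma 3.2 and Chebyshev's inequality, a random line has more than $q/4$ errors with probability at most $18\mu\eta$. So the new error fraction is at most $36\mu\eta\le\eta/\sqrt q$. Repeating this $400$ times proves (1).

For (2), suppose the support of $W$ has density $\eta\le1/100$, and regard $W$ as a corruption of the zero table. The decoder leaves $W$ unchanged. Hence $\eta\le\eta/\sqrt q$, and $\eta=0$. ∎

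### 3.2 Encoding

We use the following observation. Let $X$ be an $\mathbb F_2$-space of dimension $k$, and let $w_1,\dots,w_k$ be a $K$-basis of the $\mathbb F_2$-linear maps $X\to K$. Then the multilinear monomials $w_S=\prod_{i\in S}w_i$ form a basis of all functions $X\to K$.

Indeed, every function is a polynomial in the $w_i$. Each $w_i^2$ is again $\mathbb F_2$-linear, so it can be replaced by a linear combination of the $w_j$, which lowers the degree. Thus the $2^k$ multilinear monomials span a space of dimension $2^k$.

For $\omega=(a,b)$, $i,j\in[4]$, and $0\le k<\nu$, define a form on $\mathrm{Mat}_4(K)$ by
$$w^\omega_{ijk}(g)=\begin{cases}\big((gL(b))_{ij}\big)^{2^k}&\text{if }(k\bmod\log q)<\log Q,\\[2pt] \big((gU(a))_{ij}\big)^{2^k}&\text{otherwise.}\end{cases}$$
For each $k$, these forms span the same space as the forms $g_{ij}^{2^k}$. So for every $\omega$, the $16\nu$ forms are a basis. Define the invertible $K$-linear operator $A(\omega)$ on functions $\mathrm{Mat}_4(K)\to K$ by
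$$A(\omega)\,w^0_S=w^\omega_S .$$
Note that $A(0)$ is the identity.

Let $\mathcal V$ be the space of functions that are invariant under nonzero scalar multiplication and vanish on matrices with a zero row. The operator $A(\omega)$ is a tensor product of four operators, one for each row. Each factor commutes with scaling its row, because scaling multiplies $w^0_S$ and $w_S^\omega$ by the same amount. Each factor also preserves the value at the zero row. So each factor, and its inverse, preserves $\mathcal V$.

Every invertible matrix is a scalar multiple of a unique element of $\Gamma$. We may therefore regard $f\in F^\Gamma$ as an element of $\mathcal V$ that vanishes on singular matrices.

**Lemma 3.4.** *Fix $\omega$ and a direction $d$. Define $A_\tau$ by $(A_\tau f)(g)=(A(\omega+\tau d)f)(g\rho_d(\tau))$. Then both $A_\tau$ and $A_\tau^{-1}$, as functions of $\tau\in F$, are operator-valued polynomials of degree at most $\delta$.*

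*Proof.* Write $\omega=(a,b)$ and $d=(a',b')$. Since $U(\tau a')$ and $L(\tau b')$ commute,
$$g\rho_d(\tau)L(b+\tau b')=g\,U(\tau a')L(b),\qquad g\rho_d(\tau)U(a+\tau a')=g\,L(\tau b')U(a).$$
The matrix $U(\tau a')L(b)$ and its inverse are affine in $\tau$. The matrix $L(\tau b')U(a)$ and its inverse are affine in $\tau^Q$. Because $\tau^q=\tau$, the case distinction in the definition of the forms makes the relevant $2^k$-th powers affine in $\tau^{2^j}$ for some $j<\log Q$.

Let $w(\tau)$ be the vector of forms $g\mapsto w^{\omega+\tau d}_{ijk}(g\rho_d(\tau))$. We have shown that $w(\tau)=C(\tau)w^0$, where the entries of $C(\tau)$ and $C(\tau)^{-1}$ have degree at most $Q/2$. Since $A_\tau w^0_S=w(\tau)_S$, the degree of $A_\tau$ is at most $8\nu Q$.

The matrix entries of $A_\tau^{-1}$ are the coefficients of the monomials $w^0_S$ in the basis $\{w(\tau)_{S'}\}$. Substituting $w^0=C(\tau)^{-1}w(\tau)$ gives coefficients of degree at most $8\nu Q$. It remains to remove squares.

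Squaring permutes the forms in $w^0$. So the square of a form in $w(\tau)$ is a linear combination of the forms in $w(\tau)$, with coefficients of degree at most $3Q/2$. Any term becomes multilinear after at most $16\nu$ such replacements. The total degree is at most $8\nu Q+24\nu Q=\delta$. ∎

Fix an $F$-linear map $\phi\colon K\to F$ that is the identity on $F$. Fix an additive subgroup $H\subset F$ of size $h$. For $f\in F^\Gamma$, and for a family $\mathbf f=(f_s)_{s\in H^{16}}$ of vectors in $F^\Gamma$, define the tables
$$\mathsf{Enc}(f)(g,\omega)=\phi\big((A(\omega)f)(g)\big),\qquad \mathsf{Ext}(\mathbf f)(g,\omega)=\phi\big((A(\omega)M(\omega))(g)\big).$$
Here $M\colon F^{16}\to\mathcal V$ is the polynomial of individual degree less than $h$ with $M(s)=A(s)^{-1}f_s$ for all $s\in H^{16}$. By Lemma 3.4:

- $\mathsf{Enc}(f)$ has degree at most $\delta$, and its slot $0$ is $f$.
- $\mathsf{Ext}(\mathbf f)$ has degree at most $17h$, and its slot $s$ is $f_s$ for every $s\in H^{16}$. On lines in a direction $e_i$, its degree is less than $h+\delta$.

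We apply $\mathsf{Enc}$ to a word by placing the word in $F^\Gamma$ using (2), with zeros elsewhere.

### 3.3 The Encoding Is Almost Local

Fix sets $H_0\subset H\subset H'\subseteq F$ with $|H_0|=\delta$ and $|H'|=h+\delta$. A *right combination* of some vectors in $F^\Gamma$ is an $F$-linear combination of their right translates. All coefficients and translations in the next lemma are independent of $\mathbf f$ and computable in polynomial time.

**Lemma 3.5.** *There are $O(\delta h^{15})$ points $s_j\in F^{16}$ and residuals $r_j\in F^\Gamma$, each a right combination of the $f_s$ with at most $2q^{16}$ terms, and there are scalars $c_j(\omega)\in F$, such that the following holds. For each of the $O(\delta h^{15})$ points $\omega\in H'^{16}\setminus H^{16}$, define the correction*
$$\kappa_\omega=\phi\Big(A(\omega)\sum_jc_j(\omega)A(s_j)^{-1}r_j\Big)\Big|_\Gamma .\tag{3}$$
*Then every slot of $\mathsf{Ext}(\mathbf f)$ is a right combination of the $f_s$ and the $\kappa_\omega$ with at most $q^{33}$ terms.*

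*Proof.* For $0\le i\le16$, we define vectors $f^{(i)}_\omega$ for $\omega\in H'^{i}\times H^{16-i}$. Start with $f^{(0)}_s=f_s$. For each $g\in\Gamma$ and each such $\omega$ with $\omega_i=0$, let
$$\tau\longmapsto f^{(i)}_{\omega+\tau e_i}(g\rho_{e_i}(\tau))\qquad(\tau\in H')$$
be the polynomial of degree less than $h-\delta$ that agrees with the corresponding values of $f^{(i-1)}$ for $\tau\in H\setminus H_0$. Each $f^{(i)}_\omega$ is a right combination of the $f_s$ with at most $q^i$ terms.

Put $M^{(i)}(\omega)=A(\omega)^{-1}f^{(i)}_\omega$. Along coordinate $i$, this is $A_\tau^{-1}$ applied to a polynomial of degree less than $h-\delta$. By Lemma 3.4, it has degree less than $h$. Let $I_i$ denote ordinary interpolation from $H$ to $H'$ in coordinate $i$. Then
$$M^{(i)}=I_i\big(M^{(i-1)}+R_i\big),\qquad\text{where }R_i(s)=A(s)^{-1}\big(f^{(i)}_s-f^{(i-1)}_s\big).$$
The function $R_i$ vanishes unless the $i$-th coordinate of $s$ lies in $H_0$. So it is supported on at most $\delta(2h)^{15}$ points. Take these points, over all $i$, as the $s_j$. Take the corresponding differences $f_s^{(i)}-f_s^{(i-1)}$ as the $r_j$.

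On $H'^{16}$ we have $M=I_{16}\cdots I_1M^{(0)}$, and therefore
$$M=M^{(16)}-\sum_{i=1}^{16}I_{16}\cdots I_iR_i .$$
This identity defines the scalars $c_j(\omega)$. It shows that slot $\omega\in H'^{16}\setminus H^{16}$ of $\mathsf{Ext}(\mathbf f)$ equals $f^{(16)}_\omega+\kappa_\omega$. The slots in $H^{16}$ are the $f_s$.

Finally, $\mathsf{Ext}(\mathbf f)$ has degree less than $|H'|$ on lines in each direction $e_i$. Sixteen rounds of interpolation along these lines give all the remaining slots, and multiply the number of terms by at most $q^{16}$. ∎

## 4 Compressing Clean Tables

### 4.1 Tests

Let $t\in\Gamma$ be the diagonal matrix with $\zeta$ in position $i$, with $\zeta^{-1}$ in a position other than $i$ and $j$, and with ones elsewhere on the diagonal. Then $E_{ij}(\zeta^e)=t^eE_{ij}(1)t^{-e}$. Consequently there are $\sigma_1,\dots,\sigma_c\in\Gamma$, for an absolute constant $c$, such that every $g\in\Gamma$ can be written as
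$$g=\sigma_1^{k_1}\cdots\sigma_c^{k_c},\qquad 0\le k_i<2^\nu.\tag{4}$$
The exponents are a fixed function of $g$. They can be computed in polynomial time given discrete logarithms in $K$. Define
$$\Sigma=\big\{w\sigma_i^{2^k}w^{-1}:\ i\le c,\ 0\le k<\nu,\ w=\sigma_1^{j_1}\cdots\sigma_{i-1}^{j_{i-1}},\ 0\le j_1,\dots,j_{i-1}<T\big\}.$$
The size of $\Sigma$ is small.

**Definition 4.1.** Let $W$ be a table at a level $m\ge2$. For $p\in G$ and $\sigma\in\Sigma$, cut the sequence $(W(\sigma^jp))_{0\le j<T}$ into $n$ blocks. The tests of these sequences, over all $\sigma\in\Sigma$, are the *tests of $W$ at $p$*. Tables at level $1$ have no tests. A family of tables is **clean** if none of its tests hits.

To obtain discrete logarithms, identify $K^*$ with $\{1,\dots,2^\nu-1\}$, and let $\pi$ be the permutation $y\mapsto\zeta^y$. The *logarithm tests* of level $m$ are the tests of $(\pi^{n-1}(y),\dots,\pi(y),y)$ for all $y\in K^*$, with each field element padded to a block.

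Suppose none of them hits. Lemma 2.3, applied with $b_i=\pi^{-i}(y)$ for uniform $y$, inverts $\pi$ on a random input with probability at least $\beta$. Discrete logarithms are checkable and random self-reducible. So they can then be computed on every input, in polynomial time and with exponentially small error.

### 4.2 Reconstruction

**Lemma 4.2.** *There are a fixed polynomial $s(n)$ and a randomized polynomial-time oracle algorithm $\mathsf{Learn}$ with the following property. Let $W$ be a level-$m$ table of degree at most $\Delta^*$. If $m\ge2$, assume that $\zeta$ is given and that no logarithm test of level $m$ hits. Suppose the oracle differs from $W$ on at most a $q^{-32}$ fraction of $G$. Then, except with probability $2^{-n}$:*

1. *$\mathsf{Learn}$ outputs either $\bot$ or an oracle-free circuit of size $s(n)$ that differs from $W$ on at most a $q^{-200}$ fraction of $G$;*
2. *if $W$ is clean, it does not output $\bot$.*

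*Proof.* At level $1$ we have $|G|<q^{31}$. The oracle is then exact, and we read all of it. Now let $m\ge2$, and first suppose that $W$ is clean.

**Predicting one entry.** Fix $\sigma\in\Sigma$. Given $W(\sigma^{-j}p)$ for $1\le j\le T$, we predict $W(p)$ as follows. Choose $t\in\{0,\dots,B-1\}$ uniformly, and use $\mathsf{Guess}$ to guess the block that starts at $\sigma^{-t}p$. We already know its first $t$ symbols. If the guess agrees with them, output its next symbol. Otherwise abstain.

Let $p$ be uniform. Then the sequence of blocks is stationary, so the output is correct with probability at least $\beta$. The starting point $\sigma^{-t}p$ is independent of $t$, and a wrong output requires $t$ to be exactly the first position where the guess errs. So the output is wrong with probability at most $1/B=\beta/2$.

**Predicting a line.** Let $\lambda$ be a random line, and suppose we know $W$ on the lines $\sigma^{-j}\lambda$ for $1\le j\le T$. Run the predictor at each point of $\lambda$ with independent coins. Score $+1$ for a correct output, $-1$ for a wrong one, and $0$ for an abstention.

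The average score has mean at least $\beta/2$. By Lemma 3.2, its variance is at most $\mu+1/q$. So it exceeds $\beta/8=\Delta^*/q$, except with probability $\mathrm{small}/q$. In that case, decoding from errors and erasures recovers $W$ on $\lambda$.

**Reaching an arbitrary point.** Choose a random line $\lambda_0$, and let $p_0$ be its starting point. Query and store the oracle's values on the lines
$$(\sigma_1^{j_1}\cdots\sigma_c^{j_c},\omega)\,\lambda_0\qquad(0\le j_i<T,\ \omega\in F^{16}).$$
These are at most $q^{18}$ points, each uniformly distributed. So all stored values are correct, except with probability $q^{-14}$.

On input $p$, write $pp_0^{-1}=(g,\omega)$ and decompose $g$ as in (4). We install the exponents $k_c,\dots,k_1$, in this order. When the turn of $k_i$ comes, we know $W$ on the lines
$$(w\,\sigma_i^{\,j}\,\sigma_{i+1}^{k_{i+1}}\cdots\sigma_c^{k_c},\ \omega)\,\lambda_0$$
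for $0\le j<T$ and for every $w=\sigma_1^{j_1}\cdots\sigma_{i-1}^{j_{i-1}}$ with exponents below $T$. We treat each $w$ separately.

Suppose we know these lines for $j\in\{e+2^kj':0\le j'<T\}$, where $e=k_i\bmod2^k$. Predicting $T$ further lines, with $\sigma=w\sigma_i^{2^k}w^{-1}$, extends the range to $0\le j'<2T$. We keep the even or the odd values of $j'$, according to bit $k$ of $k_i$. This restores the invariant for $k+1$. After $\nu$ rounds we know the line with $j=k_i$.

At the end we know $W$ on $(g,\omega)\lambda_0$, whose starting point is $p$.

If $p$ is uniform, then $(g,\omega)$ is independent of $\lambda_0$, so every line we predict is a random line. The number of predictions is small. By a union bound and (1), the result is wrong with probability at most $\mathrm{small}/q\le1/2000$. Fixing all coins gives a circuit whose size is a fixed polynomial. With probability at least $1/2$, it errs on at most a $1/1000$ fraction of $G$.

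**Checking.** Whether or not $W$ is clean, $\mathsf{Learn}$ builds $O(n)$ such circuits independently. It compares each with the oracle at $O(n)$ random points, and takes the first whose observed disagreement is at most $1/200$. If there is none, it outputs $\bot$. Except with exponentially small probability, the chosen circuit has error at most $1/100$, and we apply Corollary 3.3(1). ∎

We say that an algorithm **holds** $W$ if it has a circuit as in item 1. This circuit depends on the algorithm's coins. The table $W$ itself never does.

## 5 Computing with Tables

### 5.1 Linear Maps from Left Translations

A *shift program* is a straight-line program on registers in $F^\Gamma$. Each instruction adds two registers, left-translates a register by a fixed element of $\Gamma$, or multiplies a register entrywise by a fixed vector, called a *mask*. For all shift programs below, everything except the masks can be written down in polynomial time given $\zeta$.

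**Lemma 5.1 (Routing).** *Let $\pi$ be a partial injection of $\Gamma$. The linear map that moves the entry at $g$ to $\pi(g)$, and puts zeros elsewhere, has a shift program of small length. Only the masks depend on $\pi$, and a level-$m$ parallel computation finds them from $\pi$.*

*Proof.* Call a subgroup $Y$ *routable* if the lemma holds for all $\pi$ satisfying $\pi(g)\in Yg$. Using masks, we may split the items into a constant number of classes and route each class separately.

A subgroup $\{E_{ij}(\alpha):\alpha\in K\}$ is routable by Fact 2.2. Its cosets are copies of $\{0,1\}^\nu$, and flipping a bit is a left translation.

A cyclic diagonal subgroup $\langle t\rangle$ of order $2^\nu-1$ is also routable. Cover each coset by two intervals of length $2^{\nu-1}$, and classify items by their source and target intervals. One translation makes the two intervals coincide. Within an interval, flipping bit $k$ is a translation by $t^{\pm2^k}$, so Fact 2.2 applies again.

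Next let $Y=Y_1Y_2$ be a subgroup, where $Y_1$ and $Y_2$ are routable and intersect trivially. Inside a coset of $Y$, call the $Y_1$-cosets *rows* and the $Y_2$-cosets *columns*. Each row meets each column exactly once, and there are $|Y_1|$ columns.

Form the bipartite multigraph that has an edge from each item's source row to its target row. Color it with at most $2|Y_1|$ colors. Split the colors into two classes, and within each class assign distinct columns to distinct colors. Move each item along its row to its assigned column, along that column to its target row, and along that row to its destination. Each phase is a partial injection, so $Y$ is routable.

A constant number of such steps shows that the upper triangular group $\mathsf B\le\Gamma$ and the lower unitriangular group $\mathsf U^-$ are routable.

For $\Gamma$ itself, take the cosets $\mathsf Bg$ as rows and the cosets $\mathsf U^-k$ as columns. There are at least $|\mathsf B|$ columns, so we can assign columns to items as before. However, $\mathsf Bg$ meets $\mathsf U^-k$ if and only if the leading principal minors of $kg^{-1}$ are nonzero. When they meet, they do so in exactly one point.

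Consider an item with source row $\mathsf Bg$, target row $\mathsf Bg'$, and assigned column $\mathsf U^-k$. Multiply $\det z$ by the leading minors of orders $1,2,3$ of both $kzg^{-1}$ and $kzg'^{-1}$. This is a nonzero polynomial of degree $16$ in the matrix $z$. It is therefore nonzero at some $z$ whose entries lie in a fixed $17$-element subset of $F$. Rescale this $z$ so that it lies in $\Gamma$.

Classify the items by the first such $z$. There are at most $17^{16}$ classes. In the class of $z$, use the column $\mathsf U^-kz$ in place of $\mathsf U^-k$. Distinct columns remain distinct, and all the required intersections exist, so the three phases can be carried out.

The masks are computed using linear algebra, sorting, and Fact 2.2. ∎

A *network* is a product of a small number of matrices over $F$. Each matrix has dimensions at most $\mathrm{small}\cdot|\Gamma|$, has a small number of nonzero entries in each row and column, and is constructible by a level-$m$ parallel computation.

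Cut the coordinates into registers. Classify the nonzero entries of a matrix by their source register, their target register, their rank within their row, and their rank within their column. Each class is a partial injection followed by a mask. Hence **every network has a shift program of small length**.

We represent an element of $\mathcal V$ by its values on the $O(|\Gamma|)$ nonzero matrices up to scalars. We represent an element of $K$ by $m$ elements of $F$.

**Lemma 5.2.** *For every $\omega$, the operators $A(\omega)$ and $A(\omega)^{-1}$ on $\mathcal V$ are computed by networks.*

*Proof.* Apply the four tensor factors one after another. For a given row, use one copy of its factor for each triple of other nonzero rows, taken up to a common scalar. There are $O(|K|^{11})$ such triples. So it suffices to implement one factor, on functions $K^4\to K$, with a small number of sparse layers of width $\mathrm{small}\cdot|K|^4$.

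The factor converts values to coefficients in one monomial basis, and then evaluates these coefficients in another monomial basis. For the basis of $\mathbb F_2$-coordinates, both conversions are the Möbius transform, which has $4\nu$ sparse layers.

Any two bases of linear forms differ by $O(\nu^2)$ scalings and substitutions $w_1=w_1'+\alpha w_2$. A scaling acts diagonally on coefficients. A substitution rewrites $f_0+w_1f_1$ as $f_0+w_1'f_1+\alpha w_2f_1$. So it remains to convert an expression $\sum_jw_jf_j$, with each $f_j$ multilinear, to multilinear form.

Write $f_j=f_j'+w_jf_j''$, where $f_j'$ and $f_j''$ do not involve $w_j$. Write $w_j^2=\sum_kc_{jk}w_k$. Then
$$\sum_jw_jf_j=\sum_jw_jf_j'+\sum_kw_k\Big(\sum_jc_{jk}f_j''\Big).$$
The first sum is multilinear. The second has the original form, with smaller degree. Each such round is one sparse layer, and $4\nu+1$ rounds suffice. ∎

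### 5.2 Constants and Plans

Write $f^\vee(g)=f(g^{-1})$. A *selection* is one of the following linear maps from $F^{\Gamma_m}$ to words, all defined using (2):

- **(S1)** Read the word placed in $f$. Optionally, flip one address bit, or zero the entries at which one address bit is $0$.
- **(S2)** Read the word placed in $f$, cut it into $q^{15}$ words of level $m-1$, and output one of them.
- **(S3)** Write all of $f$ as a zero-padded string of length $2^{15\nu+4}$, cut it into words of level $m-1$, and output one of them.

Only (S1) is used at level $1$. We fix networks, and their shift programs, for the following $\mathrm{poly}(n)$ maps:

- for each selection $\Lambda$ and each $\omega$, the map from $f$ to slot $\omega$ of $\mathsf{Enc}(\Lambda f)$, where an output of level $m-1$ is placed using $\Gamma_{m-1}\hookrightarrow\Gamma_m$;
- for each $\omega$, the maps $f\mapsto A(\omega)^{-1}f^\vee$ and $M\mapsto\phi(A(\omega)M)|_\Gamma$.

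For each mask in these programs, form the table $\mathsf{Ext}(\mathbf f)$ in which every $f_s$ equals that mask. These $\mathrm{poly}(n)$ tables are the **constants** of level $m$. A level-$m$ parallel computation produces all of them from scratch.

A shift program can be *simulated on tables*. Replace each register by a table, each translation by the same left translation on $G$, and each mask by its constant. This runs the program simultaneously in every slot $s\in H^{16}$. It creates one table per instruction, and it raises degrees by at most $\mathrm{small}\cdot h$ in total.

Let $m'\in\{m,m-1\}$. A level-$m'$ table $V$ is **local** in a collection of level-$m$ tables if, for each $\omega$, the entry $V(g,\omega)$ is a polynomial-time function of at most $q^{100}$ entries $W_j(\iota_j(g),\omega_j)$ of those tables. Here each $\iota_j\colon\Gamma_{m'}\to\Gamma_m$ is a polynomial-time injection, and $W_j$, $\iota_j$, and $\omega_j$ do not depend on $g$.

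If we hold the $W_j$, a union bound shows that we can compute $V$ on all but a $q^{100}\cdot2q^{31}\cdot q^{-200}\le q^{-32}$ fraction of its entries. This is the oracle that Lemma 4.2 needs.

A **plan** is a list of tables of degree at most $\Delta^*$. Each is local in some given input tables, the constants, and the earlier tables in the list. To *run* a plan, we call $\mathsf{Learn}$ on its tables in order. The run *fails* if a call returns $\bot$.

Level $m$ is **ready** if we know $\zeta$, we hold the constants, and, when $m\ge2$, no logarithm test hits. We make $\mathrm{poly}(n)$ calls in total to subroutines that err with probability at most $2^{-n}$. From now on we assume that none of them errs. Lemma 4.2 then gives the following.

**Fact 5.3.** *Suppose the levels involved are ready and the inputs are held. Running a plan of length $\mathrm{poly}(n)$ takes polynomial time. Either the run fails, or we hold all of the plan's tables afterwards. If the plan is clean, the run does not fail.*

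Neither circuit sizes nor error fractions accumulate along a plan, because each call to $\mathsf{Learn}$ resets both. Independently of any run, a parallel computation can produce all tables of a plan exactly from its inputs, by applying the local rules.

**Lemma 5.4 (Re-encoding).** *Let $Y$ be a table of degree at most $\mathrm{small}\cdot h$ whose slot $0$ is $f$, and let $\Lambda$ be a selection. There is a plan of length $\mathrm{poly}(n)$, with input $Y$, that ends with $\mathsf{Enc}(\Lambda f)$. Consequently, every word instruction has a plan of length $\mathrm{poly}(n)$ that takes the encodings of its operands to the encoding of its result.*

*Proof.* For each $\omega$, simulate on $Y$ the shift program for slot $\omega$ of $\mathsf{Enc}(\Lambda f)$. The desired vector appears in slot $0$ of the output table. So $\mathsf{Enc}(\Lambda f)$ is local in these output tables. All degrees are at most $\mathrm{small}\cdot h$, which is at most $\Delta^*$ by (1).

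For a word instruction, let $Y$ be a constant function, $\mathsf{Enc}(x)+\mathsf{Enc}(y)$, $\mathsf{Enc}(x)\cdot\mathsf{Enc}(y)$, or $\mathsf{Enc}(x)$, as appropriate. Then use a selection of type (S1). ∎

The result of an instruction again has degree at most $\delta$. So there is a single bound $\Delta_0=\mathrm{small}\cdot h$ on the degrees in the plan of a word program, whatever its length.

### 5.3 Evaluating Tests with Fewer Tables

Lemma 5.4 spends many tables on one operation. The next lemma re-encodes $h^{16}$ tables at once and spends far fewer than $h^{16}$ new ones. Its outputs are never compressed.

**Lemma 5.5 (Transposition).** *Let $f_{s,t}\in F^\Gamma$ for $s,t\in H^{16}$. For each $t$, let $Y_t$ be a table of degree at most $\Delta$ whose slot $s$ is $f_{s,t}$ for every $s\in H^{16}$. Put*
$$Z_s=\mathsf{Ext}\big((f_{s,t}^\vee)_{t\in H^{16}}\big).$$
*There is a list of $\mathrm{small}\cdot\delta h^{15}$ tables, of degree at most $\Delta+\mathrm{small}\cdot h$, such that:*

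1. *each is either a linear combination of at most $2q^{16}$ left translates of the $Y_t$, or local in the earlier tables and the constants;*
2. *each entry $Z_s(g,\omega)$ is a linear combination of at most $q^{33}$ entries of these tables and of the $f_{s,t}$, at positions that are bijective functions of $g$.*

*Proof.* Apply Lemma 3.5 to every $Z_s$. We have $f^\vee(g\rho)=f(\rho^{-1}g^{-1})$, so right translation of $f^\vee$ corresponds to left translation of $f$. Let $r_j$ be a residual for $Z_s$. Then $r_j^\vee$ is a linear combination of left translates of the vectors $f_{s,t}$, $t\in H^{16}$. Its coefficients and translations do not depend on $s$.

Form the same combination of the tables $Y_t$. The result is a single table, of degree at most $\Delta$, that contains $r_j^\vee$ for every $s$, in slot $s$.

Now evaluate (3) in all slots at once:

1. For each $j$, simulate the shift program for $f\mapsto A(s_j)^{-1}f^\vee$.
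2. For each $\omega\in H'^{16}\setminus H^{16}$, combine the resulting tables, register by register, with coefficients $c_j(\omega)$.
3. For each such $\omega$, simulate the shift program for $M\mapsto\phi(A(\omega)M)|_\Gamma$.

There are $O(\delta h^{15})$ values of $j$ and of $\omega$, and each costs a small number of tables. Slot $s$ of the final tables contains the corrections for $Z_s$. Item 2 now follows from Lemma 3.5. ∎

**Lemma 5.6 (Halving).** *Let $\mathcal W$ be a list of more than $h^{16}$ tables at a level $m\ge2$, each of degree at most $\Delta\le\mathrm{small}\cdot h$. There is a plan $\mathsf{Half}(\mathcal W)$, with inputs $\mathcal W$, that has at most $|\mathcal W|/2$ tables. Their degrees exceed $\Delta$ by at most $\mathrm{small}\cdot h$, a bound that does not depend on $\Delta$.*

*There are also $\mathrm{poly}(n)\cdot|\mathcal W|$ verdict tables of degree at most $17h$, local in $\mathcal W\cup\mathsf{Half}(\mathcal W)$. They are all zero if and only if $\mathcal W$ is clean.*

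*Proof.* Let $\Phi$ be an arithmetic circuit over $F$ that takes the values $W(\sigma^jp)$, for $\sigma\in\Sigma$ and $0\le j<T$, and outputs $1$ if a test of $W$ at $p$ hits and $0$ otherwise. It extracts bits using traces, and then evaluates $\mathsf{Code}$ and $\Pi$ gate by gate. **The size of $\Phi$ is small.**

Split $\mathcal W$ into at most $2|\mathcal W|/h^{16}$ groups $(W_t)_{t\in H^{16}}$, repeating a table to fill the last group. Split $F^{16}$ into cosets $s_0+H^{16}$. Fix one group and one coset.

For a gate $v$ of $\Phi$, let $f^v_{s,t}(g)$ be its value for the table $W_t$ at the point $p=(g,s_0+s)$. This value can be recomputed directly from a small number of entries of $W_t$.

Process the gates in topological order. For each gate $v$, we append tables to the plan so that the tables
$$X^v_t=\mathsf{Ext}\big((f^v_{s,t})_{s\in H^{16}}\big)$$
become local in $\mathcal W$ and the plan, with at most $q^{34}$ queries per entry.

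First we define tables $Y_t$ whose slot $s$ is $f^v_{s,t}$:

- At an input gate, $Y_t$ is a left translate of $W_t$.
- At a constant gate, $Y_t$ is a constant function.
- At a sum or product of gates $u$ and $u'$, $Y_t$ is $X_t^u+X_t^{u'}$ or $X_t^u\cdot X_t^{u'}$.

In every case the degree is at most $\max(\Delta,34h)$.

Apply Lemma 5.5 to $(Y_t)$ to obtain $(Z_s)$, and apply it again to $(Z_s)$. The second application produces exactly $(X^v_t)$. We append to the plan only the two lists supplied by that lemma.

By item 2 of the lemma, each entry of $Z_s$ or $X_t^v$ needs at most $q^{33}$ entries of the plan and values of $f^v$. We obtain each value of $f^v$ by evaluating $\Phi$ directly on $\mathcal W$. So the bound of $q^{34}$ queries holds, however deep the gate $v$ is. By item 1, every appended table is local.

The verdict tables are the $X^v_t$ for the output gate, over all groups and cosets. They all vanish exactly when every output of $\Phi$ is zero. The length of the plan is at most
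$$\frac{2|\mathcal W|}{h^{16}}\cdot\Big(\frac qh\Big)^{16}\cdot\mathrm{small}\cdot\delta h^{15}\ \le\ |\mathcal W|\cdot\mathrm{small}\cdot\frac{(q/h)^{17}}{\sqrt q}\ \le\ \frac{|\mathcal W|}2,$$
where we used $\delta=32\nu\sqrt q$ and (1). ∎

## 6 The Pseudodeterministic Algorithm

### 6.1 Deciding Whether a Family Is Clean

Suppose we can compute a table of degree at most $\Delta^*$ with error fraction at most $q^{-32}$. By Corollary 3.3(2), sampling $O(n)$ entries then decides whether the table is zero.

**Lemma 6.1 (Closure).** *Let $\mathcal W$ be a list of $\mathrm{poly}(n)$ level-$m$ tables of degree at most $\Delta_0$. There is a family $\mathrm{cl}(\mathcal W)\supseteq\mathcal W$, determined by $\mathcal W$ and $\Pi$, such that:*

1. *it has $\mathrm{poly}(n)$ tables, and a level-$m$ parallel computation produces it from $\mathcal W$;*
2. *if levels $1,\dots,m$ are ready and we hold $\mathcal W$, then we can decide in randomized polynomial time whether $\mathrm{cl}(\mathcal W)$ is clean.*

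*Proof.* For $m=1$, let $\mathrm{cl}(\mathcal W)=\mathcal W$. It has no tests, so it is clean. Now let $m\ge2$.

**Halving.** Set $\mathcal W_0=\mathcal W$ and $\mathcal W_{i+1}=\mathsf{Half}(\mathcal W_i)$, and stop at the first $k$ with $|\mathcal W_k|\le h^{16}$. There are $O(\log n)\le n$ rounds. So all degrees remain at most $\mathrm{small}\cdot h$.

**Moving down one level.** For each table of $\mathcal W_k$ and each slot, translate that slot to $0$, and apply Lemma 5.4 with every selection of type (S3). This encodes all entries of $\mathcal W_k$ as words of level $m-1$. Let $\mathcal I$ be the set of level-$m$ tables used in doing so.

Consider the following parallel computation, whose input is the list of entries of $\mathcal W_k$. It recomputes the constants and $\mathcal I$, evaluates all tests of $\mathcal W_k\cup\mathcal I$, and outputs a word that is zero if and only if none of them hits. Compile it into a word program at level $m-1$.

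Let $\mathcal W'$ consist of the encoded input words and the plan of this program. Define
$$\mathrm{cl}(\mathcal W)=\mathcal W_0\cup\dots\cup\mathcal W_k\cup\mathcal I\cup\mathrm{cl}(\mathcal W').$$
Since $|\mathcal W_k|\le h^{16}$, the sizes of $\mathcal I$ and $\mathcal W'$ are bounded by a fixed polynomial, which depends on neither $|\mathcal W|$ nor $m$. Thus $|\mathrm{cl}(\mathcal W)|\le2|\mathcal W|+m\cdot\mathrm{poly}(n)$. The tables after $\mathcal W$ form a single plan with inputs $\mathcal W$. This proves item 1.

**Deciding.** Run this plan. If the run fails, answer "not clean", which is correct by Fact 5.3. Otherwise we hold every table in the closure.

The verdict tables of Lemma 5.6 then tell us whether $\mathcal W_0,\dots,\mathcal W_{k-1}$ are clean. The encoded output word in $\mathcal W'$ tells us whether $\mathcal W_k\cup\mathcal I$ is clean. The corresponding checks at the lower levels cover the rest of the closure. ∎

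### 6.2 Available Words

A circuit for $\mathsf{Enc}(z)$ is only approximately correct. We will also need to read individual entries of $z$, and to use pieces of $z$ at lower levels.

For a word $z$ of level $1$, let $\mathrm{Tree}(z)$ be empty. For a word $z$ of level $m\ge2$, let $z_1,\dots,z_{q^{15}}$ be its pieces of level $m-1$. Let $\mathrm{Tree}(z)$ consist of

- the plans of Lemma 5.4, with selections (S2), that take $\mathsf{Enc}(z)$ to each $\mathsf{Enc}(z_i)$, and
- all the families $\mathrm{Tree}(z_i)$.

This family may contain exponentially many tables. However, $z$ has $N_m/N_j$ pieces of level $j$, and each contributes $\mathrm{poly}(n)\cdot N_j$ entries. So a level-$m$ parallel computation can produce $\mathrm{Tree}(z)$ from $z$ and evaluate all of its tests.

Call $z$ **available** if we hold $\mathsf{Enc}(z)$ and $\mathrm{Tree}(z)$ is clean.

**Lemma 6.2.** *Suppose levels $1,\dots,m$ are ready and a level-$m$ word $z$ is available. In polynomial time we can make its pieces available (if $m\ge2$), and we can read any entry of $z$.*

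*Proof.* The plans for the pieces are clean, so running them does not fail. Also, $\mathrm{Tree}(z_i)\subseteq\mathrm{Tree}(z)$. To read an entry, repeatedly pass to the piece that contains it. At level $1$, a held table is known exactly. ∎

### 6.3 Executing a Program or Finding a Canonical Hit

Consider a level-$m$ word instruction $J$, applied to specific operands, and let $z$ be its result. Let $\mathcal W_J$ be the concatenation of two plans:

1. the plan of $J$;
2. the plan of a level-$m$ word program that takes $z$ and outputs the zero word if and only if $\mathrm{Tree}(z)$ is clean.

The **family of $J$** is
$$\mathcal F_J=\mathrm{Tree}(z)\cup\mathrm{cl}(\mathcal W_J).$$
It is determined by $\Pi$, the instruction, and the operands. We order its tests in a fixed way. A level-$m$ parallel computation can produce $\mathcal F_J$ from the operands and find its first hit, if there is one.

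**Lemma 6.3.** *Suppose levels $1,\dots,m$ are ready and we hold the encodings of the operands of $J$. In randomized polynomial time, we can decide whether $\mathcal F_J$ is clean. If it is, the result of $J$ becomes available.*

*Proof.* Run $\mathcal W_J$. If the run fails, then $\mathcal F_J$ is not clean. Otherwise, use Lemma 6.1 to decide whether $\mathrm{cl}(\mathcal W_J)$ is clean. Then test the encoded output word for zero, which decides whether $\mathrm{Tree}(z)$ is clean. If both are clean, then $z$ is available, since we hold $\mathsf{Enc}(z)\in\mathcal W_J$. ∎

**Proposition 6.4.** *Suppose levels $1,\dots,m$ are ready. Let $P$ be a level-$m$ word program of length $\mathrm{poly}(n)$ whose inputs are available. There is a randomized polynomial-time procedure $\mathsf{Run}(m,P)$ that either makes all outputs of $P$ available or returns a string accepted by $\Pi$. Which case occurs, and which string is returned, depend only on $\Pi$, $P$, and the input words.*

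*Proof.* Go through the instructions of $P$ in order, applying Lemma 6.3 to each. If all their families are clean, then all results become available. This is always the case at level $1$.

Otherwise, let $J$ be the first instruction whose family is not clean. Its operands are available, so Lemma 6.2 makes their pieces available at level $m-1$. By Fact 2.1, there is a level-$(m-1)$ word program $P_J$ that computes the first hit of $\mathcal F_J$ from these pieces.

Abandon $P$ and call $\mathsf{Run}(m-1,P_J)$. If this call returns a string, return that string. If it makes the output of $P_J$ available, read the hit using Lemma 6.2 and return it. In both cases, $\Pi$ accepts the returned string.

The instruction $J$ is determined by which families are clean. This depends only on $\Pi$, $P$, and the input words. By induction on $m$, the same is true of the returned string.

There is at most one recursive call at each level, and there are at most $n$ levels. The length of $P_J$ is bounded by a fixed polynomial, because $P_J$ concerns a single instruction and does not depend on the rest of $P$. Its inputs are held by circuits of the fixed size $s(n)$. So the costs of the different levels add up, and the total is polynomial. ∎

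### 6.4 Proof of Theorem 1.2

At level $1$ all objects have polynomial size, so we make it ready by direct computation.

Suppose levels $1,\dots,m-1$ are ready, where $2\le m\le m^*$. Consider the parallel computation, with no input, that outputs:

- the generator $\zeta$ of level $m$;
- all constants of level $m$;
- the first hit, if there is one, among the tests of these constants and the logarithm tests of level $m$.

Compile it into a word program at level $m-1$, and apply Proposition 6.4. If a string is returned, output it and stop. Otherwise the outputs are available, and we can read them by Lemma 6.2. If they contain a hit, output it and stop.

In the remaining case, no logarithm test hits and the constants are clean. Read $\zeta$, and apply $\mathsf{Learn}$ to each constant, answering its queries by Lemma 6.2. None of these calls fails. Level $m$ is now ready, and its constants are held by circuits of size $s(n)$.

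If we have not stopped by the time level $m^*$ is ready, consider exhaustive search for the lexicographically first input accepted by $\Pi$. Since $N_{m^*}\ge2^n$, this is a level-$m^*$ parallel computation. Compile it and apply Proposition 6.4. Output the returned string, or else read and output the result of the search.

In every case the output is accepted by $\Pi$. By Proposition 6.4, both the stopping point and the output are determined by $\Pi$ alone, provided that no subroutine errs. The algorithm makes at most $n$ top-level calls to $\mathsf{Run}$, so it takes polynomial time. We impose this time bound on all executions. There are $\mathrm{poly}(n)$ subroutine calls, each of which errs with probability at most $2^{-n}$. The canonical string is therefore output with probability at least $1-\mathrm{poly}(n)\,2^{-n}\ge2/3$. ∎
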